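\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,braket,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\QCMA}{\mathsf{QCMA}}
\newcommand{\Thr}{\mathrm{Thr}}
\newcommand{\Unif}{\mathrm{Unif}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Err}{\mathrm{Err}}

\begin{document}

\title{Pseudorandom Unitaries Survive the Collapse of $\QMA$}
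\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $\QMA$ oracle optimizes over quantum states, but its inputs are classical strings. We show that this limitation leaves room for quantum cryptography, even when every black box is a Boolean function. Specifically, there is a classical oracle relative to which:
\begin{itemize}
\item $\mathsf{P}=\QMA=\QMA(2)=\mathsf{QIP}=\mathsf{QMIP}$, for promise problems as well as languages; and yet
\item strong pseudorandom unitaries exist, with classical keys and with security against polynomial-time quantum adversaries that hold quantum advice.
\end{itemize}
This settles a problem of Kretschmer (2021), restated by Kretschmer, Qian, Sinha, and Tal (2023) and by Kretschmer, Qian, and Tal (2025). The strongest earlier collapse compatible with pseudorandom states, relative to a classical oracle, was $\mathsf{P}=\QCMA$ (Cakan, 2026).

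We build on the random restriction method that Aaronson, Ingram, and Kretschmer developed for the $\QMA$ hierarchy. Our two new tools are a stability theorem for constant-depth circuits of $\QMA$ gates that need not satisfy any promise, and a theorem showing that queries to a suitable random unitary are of no help in choosing questions for such circuits.
\end{abstract}

\tableofcontents

\section{Introduction}

If $\mathsf{P}=\mathsf{NP}$, then one-way functions do not exist, and most of classical cryptography disappears with them. It is much less clear which collapse would be fatal to quantum cryptography. Natural test cases are the \emph{pseudorandom states} and \emph{pseudorandom unitaries} of Ji, Liu, and Song \cite{JLS18}: keyed families that are efficient to produce but look Haar-random to efficient observers. Pseudorandom unitaries yield pseudorandom states, which in turn yield commitments and secure computation \cite{AQY22,MY22}. Kretschmer \cite{Kre21} showed that a $\mathsf{PP}$ oracle breaks them. Below $\mathsf{PP}$, there are three increasingly strong questions:
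\begin{enumerate}[(1)]
\item Can quantum pseudorandomness exist if $\mathsf{P}=\mathsf{NP}$?
\item Can it exist if $\mathsf{P}=\QCMA$, so that even quantum-computable functions can be inverted?
\item Can it exist if $\mathsf{P}=\QMA$?
\end{enumerate}
This paper is about question (3).

\subsection{The Contrast with Quantum Oracles}

Kretschmer \cite{Kre21} gave a \emph{unitary} oracle relative to which $\mathsf{BQP}=\QMA$ and pseudorandom unitaries exist. His oracle applies Haar-random unitaries. By concentration of measure, the optimal acceptance probability of a verifier barely depends on which large unitaries were drawn. So the part of the oracle that collapses $\QMA$ need not know them.

A classical oracle allows no such shortcut. Its bits can be read exactly, and once $\mathsf{P}=\mathsf{NP}$ an adversary can search all keys for any short pattern of bits. For example, the standard construction of pseudorandom states from random binary phases is broken in this way \cite{Kre21}. Moreover, a separation by a unitary oracle leaves open the possibility of a proof that relativizes to all classical oracles. This led to the following problem.

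\begin{problem}[\cite{Kre21,KQST23,KQT25}]
\label{prob:main}
Is there a classical oracle relative to which $\mathsf{P}=\QMA$ (or at least $\mathsf{BQP}=\QMA$) and pseudorandom states exist? What about pseudorandom unitaries?
\end{problem}

\subsection{Classical Oracles}

Progress on Problem~\ref{prob:main} has drawn on the work of Aaronson, Ingram, and Kretschmer \cite{AIK22}, although that paper does not consider pseudorandom states or unitaries. Their method has three parts. One collapses a class by adding an oracle that recursively answers its questions. One uses random restrictions to show that each answer is insensitive to small random changes in the rest of the oracle. Finally, the BBBV hybrid argument \cite{BBBV97} shows that a quantum algorithm cannot notice those changes either.

In this way, Kretschmer, Qian, Sinha, and Tal \cite{KQST23} obtained single-copy pseudorandom states with $\mathsf{P}=\mathsf{NP}$. Kretschmer, Qian, and Tal \cite{KQT25} then obtained quantum-computable one-way functions with $\mathsf{P}=\mathsf{NP}$, and hence pseudorandom unitaries. This answers question (1), but it necessarily keeps $\mathsf{BQP}\ne\QCMA$.

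Two recent papers come closest to ours. Gulati, Khurana, and Tomer \cite{GKT26} proved that five random phase layers, interleaved with Hadamard transforms, form a strong pseudorandom unitary. They also proved it secure against uniform adversaries that can query suitable completions of $\QMA^{\mathsf{PH}}$ or $\QMA(2)^{\mathsf{PH}}$ problems about the underlying random oracle. Their verifiers cannot themselves query those completions, so no collapse of $\QMA$ results. Cakan \cite{Cak26} answered question (2), with a classical oracle relative to which $\mathsf{P}=\QCMA$ and pseudorandom states exist, along with several public-key primitives. His pseudorandom unitaries have quantum keys, and relative to his oracle $\mathsf{P}\neq\QMA$.

Two other developments are relevant. A positive answer to Problem~\ref{prob:main} with $\mathsf{P}=\QMA$ implies an oracle with $\mathsf{P}=\QMA\ne\mathsf{PP}$. That weaker question, raised in \cite{AIK22}, was recently answered by Wang \cite{Wan26} using diagonalization. Also, the Aaronson--Ambainis conjecture is now a theorem \cite{Tur26}, and its strong form lets one simulate quantum verifiers with \emph{classical} witnesses relative to a random oracle \cite{CKT26}. We use neither development.

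\subsection{Our Results}

We answer Problem~\ref{prob:main} affirmatively, in its strongest form.

\begin{theorem}[Theorem~\ref{thm:main}, restated]
\label{thm:intro}
There is a classical oracle relative to which
\[
\mathsf{P}=\QMA=\QMA(2)=\mathsf{QIP}=\mathsf{QMIP},
\]
also as classes of promise problems, and strong pseudorandom unitaries exist. They are secure against polynomial-time quantum adversaries with polynomial-size quantum advice that may depend on the oracle.
\end{theorem}

Here ``strong'' means that the adversary has adaptive, controlled access to the unitary and to its inverse, transpose, and complex conjugate. The unitary is a constant number of Hadamard transforms and phase layers read from a random oracle. The following table compares Theorem~\ref{thm:intro} with earlier work.

\begin{center}
\begin{tabular}{llll}
\hline
Source & Oracle & Collapse & Pseudorandom object\\
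\hline
\cite{Kre21} & unitary & $\mathsf{BQP}=\QMA$ & unitaries\\
\cite{KQST23} & classical & $\mathsf{P}=\mathsf{NP}$ & single-copy states\\
\cite{KQT25} & classical & $\mathsf{P}=\mathsf{NP}$ & unitaries\\
\cite{GKT26} & classical & none (one $\QMA$ layer over $\mathsf{PH}$) & strong unitaries\\
\cite{Cak26} & classical & $\mathsf{P}=\QCMA$ & states; unitaries with quantum keys\\
Theorem~\ref{thm:intro} & classical & $\mathsf{P}=\QMA=\mathsf{QMIP}$ & strong unitaries\\
\hline
\end{tabular}
\end{center}

Theorem~\ref{thm:intro} shows that no relativizing proof can turn a pseudorandom unitary into a hard problem in $\QMA$, or in $\mathsf{QSZK}\subseteq\mathsf{QIP}$. Nor can one turn it into a quantum-computable one-way function, since inverting such a function is a $\QCMA$ task. The last statement was known for fully black-box constructions \cite{GKT26}. On the other hand, $\mathsf{PP}$ cannot be added to the list of collapsing classes, because the attack of \cite{Kre21} relativizes.

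\subsection{Proof Techniques}

Our starting point is the restriction argument for $\QMA$ in \cite[Section 5]{AIK22}. Fix an input and an optimal witness for it. After a random restriction, the few surviving variables that the verifier queries heavily form a certificate. The verifier is then close to a narrow DNF, and H\r{a}stad's switching lemma turns the DNF into a decision tree.

That argument may ignore inputs that violate the promise. An oracle that collapses $\QMA$ cannot, since it must answer every question and later verifiers can read the answers. It was observed in \cite{AIK22} that answering $1$ with probability equal to the verifier's value $v$ gives away all of $\mathsf{PP}$. Gulati, Khurana, and Tomer \cite{GKT26} use a clipped version of this rule for their single layer. We instead answer $1$ with probability $(1+v)/3$. Then every answer is a fair coin with constant probability, and this lets us handle any constant number of layers.

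\begin{theorem}[Theorem~\ref{thm:stability}, informal]
Take a constant-depth circuit of such noisy $\QMA$ gates, and resample a small random fraction of its inputs. The old and new evaluations can be coupled so that an unbounded observer, who sees the entire old evaluation, cannot point to a wire that will change.
\end{theorem}

The difficulty is that a decision tree only approximates a verifier's value. Among exponentially many gates, many will be rounded wrongly. We cancel the approximation error \emph{exactly}, by slightly biasing a sparse random set of the fair coins. Those coins are then treated as variables that survive all later restrictions.

\bigskip

For security we would like to resample the part of the oracle that belongs to the secret key, as in \cite{KQT25,GKT26}. But the adversary also has access to the secret unitary, which might tell it which wires will change. To rule this out, we first use the stability theorem a second time. It shows that the probability that a given wire changes is \emph{insensitive}: slightly biasing all the phases of the secret unitary hardly affects it. We then prove the following.

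\begin{theorem}[Theorem~\ref{thm:decorrelation}, informal]
An algorithm that queries our unitary cannot select, from a family of insensitive functions, one that is unusually large on the unitary's description.
\end{theorem}

The proof shows that an insensitive function is nearly uncorrelated with any function whose gradient is spread over many coordinates. It then shows that the output probabilities of the algorithm have spread gradients in the phases at the middle of our circuit. For that step we write the gradient, up to a small error, as a second derivative of an expression that contains fresh random signs.

Some smaller ideas are borrowed. Choosing between two presampled values by a Boolean switch follows \cite{KQT25,GKT26}. Insensitivity is a form of the coin problem \cite{SV10,Aar10}, whose connection to first-order correlations is known \cite{Agr20}. Differentiating along a measure-preserving rotation is in the spirit of Maurey and Pisier \cite{Pis86}. To handle advice, we use a pigeonhole argument on mutual information like the one in correlation rounding \cite{RT12}.

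\section{Preliminaries}

\subsection{Notation and Basic Tools}

The security parameter is $n$, and $N=2^n$. We write $H$ for the $n$-qubit Hadamard transform. For a matrix, $\|\cdot\|$ is the operator norm. If $J$ is a linear map from $N\times N$ matrices to a Hilbert space, then $\|J\|_{\HS}^2=\sum_X\|J[X]\|^2$, where $X$ ranges over any orthonormal basis for the trace inner product. The same notation is used for bilinear maps. We need the following standard facts.

\begin{fact}[Chernoff bound]
\label{fact:chernoff}
If $X$ is a sum of independent $[0,1]$-valued random variables and $t\ge6\E X$, then $\Pr[X\ge t]\le2^{-t}$.
\end{fact}

\begin{fact}[Switching lemma \cite{Has87,Tha09}]
\label{fact:switching}
Take a DNF of width $w$. Leave each variable free with probability $p<1/9$, and otherwise fix it to a uniform bit, independently. Except with probability $(9pw)^t$, the result has a decision tree of depth at most $t$.
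\end{fact}

\begin{fact}[Bernstein's inequality]
\label{fact:bernstein}
If $P(t)=\sum_{|k|\le m}P_ke^{ikt}$ has coefficients in a normed space, then $\|P'(0)\|\le m\max_t\|P(t)\|$.
\end{fact}

\begin{fact}[Bonami's inequality; see \cite{OD14}]
\label{fact:bonami}
If $P$ is a polynomial of degree $2$ in independent uniform signs, with coefficients in a Hilbert space, then $\E\|P\|^4\le81(\E\|P\|^2)^2$.
\end{fact}

The last two facts follow from their scalar versions, by applying a linear functional and by Minkowski's inequality, respectively.

\begin{fact}[Holevo's bound and Pinsker's inequality]
\label{fact:info}
Let $\chi$ be a $T$-qubit register whose state depends on classical random variables $X,Y$. Then $I(\chi:X)\le T$. Replacing the state of $\chi$ by its conditional average given $Y$ changes the joint state of $(\chi,X,Y)$ by at most $\sqrt{I(\chi:X\mid Y)}$ in trace distance.
\end{fact}

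\subsection{Query Algorithms and Verifiers}

The \emph{sampled query} of a quantum algorithm is the address obtained by stopping just before a uniformly random one of its queries and measuring the query register.

\begin{lemma}[\cite{BBBV97}]
\label{lem:bbbv}
Let an algorithm make $T$ queries to a string, and let $q$ be its sampled query when that string is $y$. Then its acceptance probabilities on $y$ and $y'$ differ by at most $2T\sqrt{\Pr[y_q\ne y'_q]}$.
\end{lemma}

By Jensen's inequality, this remains true when $y$, $y'$, the initial state, and the algorithm's other gates are jointly random.

A \emph{verifier} $V$ is a quantum circuit with oracle gates, together with a specification of its provers: one witness, two unentangled witnesses, or interaction with one or several entangled provers. These choices give $\QMA$, $\QMA(2)$, $\mathsf{QIP}$, and $\mathsf{QMIP}$. The \emph{value} $\val_V(\cO)$ is the supremum, over prover strategies, of the acceptance probability with oracle $\cO$. We use only one property of values.

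\begin{definition}
A $[0,1]$-valued function $\varphi$ of finitely many variables is \emph{$L$-certified} if for every input $y$ there are weights $w_i\ge0$ with $\sum_iw_i\le1$ such that, for all $y'$,
\[
\varphi(y')\ge\varphi(y)-L\Big(\sum_{i:\,y_i\ne y_i'}w_i\Big)^{1/2}.
\]
\end{definition}

\begin{lemma}
\label{lem:certified}
If $V$ has at most $T$ oracle gates, then $\val_V$ is $2T$-certified.
\end{lemma}

\begin{proof}
Together with a fixed strategy, $V$ is a $T$-query algorithm. Take strategies whose acceptance probabilities on $y$ tend to $\val_V(y)$, and pass to a subsequence along which the distribution of the sampled query converges. By Lemma~\ref{lem:bbbv}, the limit is a valid choice of weights.
\end{proof}

Being $L$-certified is preserved when variables are fixed, or are grouped into variables over a larger alphabet. Applying a nondecreasing $c$-Lipschitz map to the output multiplies $L$ by at most $c$.

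\subsection{Pseudorandom Unitaries}

A \emph{query} to an $n$-qubit unitary $U$ applies one of $I,U,U^\dagger,U^{\mathsf T},\overline U$, as selected coherently by a control register.

\begin{definition}
A family $\{U_k\}_{k\in\{0,1\}^n}$ of $n$-qubit unitaries is a \emph{strong pseudorandom unitary relative to $\cO$} if the following hold.
\begin{enumerate}[(a)]
\item Given $k$, a polynomial-time quantum algorithm with oracle $\cO$ implements $U_k$, up to exponentially small error.
\item For every polynomial-time quantum algorithm $\cA$ and every sequence of polynomial-size states $\chi_n$, which may depend on $\cO$, the \emph{advantage}
\[
\Pr_k\left[\cA^{\cO,U_k}(1^n,\chi_n)=1\right]-\Pr_{U\sim\mathrm{Haar}}\left[\cA^{\cO,U}(1^n,\chi_n)=1\right]
\]
is negligible in absolute value. Queries to $\cO$ may be made in superposition.
\end{enumerate}
\end{definition}

A \emph{table} is a function $h:\{0,1\}^n\to\mathbb Z_N$. It specifies the diagonal unitary $\ket y\mapsto e^{2\pi ih(y)/N}\ket y$. A \emph{five-layer circuit} is a product $F_5HF_4HF_3HF_2HF_1$ in which each $F_j$ is specified by a table. The following information-theoretic result is the only one that we use from \cite{GKT26}.

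\begin{theorem}[{\cite[Sections 2.1 and 2.2]{GKT26}}]
\label{thm:gkt}
A computationally unbounded algorithm that makes $T$ queries to a unitary has advantage $O(T^2N^{-1/8})$ in distinguishing a five-layer circuit with independent uniform tables from a Haar-random unitary.
\end{theorem}

The bound is stated there for $3(2T)^{16}\le N$, and is trivial otherwise.

\section{Random Restrictions for Noisy \texorpdfstring{$\QMA$}{QMA} Circuits}

Our goal in this section is the stability theorem. Quantum computation enters only through the notion of a certified function.

\subsection{Noisy Circuits and Their Coupling}

\begin{definition}
A \emph{$(K,d)$-circuit} has finitely many inputs over finite alphabets, at most $2^K$ Boolean gates arranged in layers $1,\ldots,d$, and a noise level $\alpha\in[1/K,1/2]$. Gate $j$ is labeled by a $K$-certified function $\varphi_j$ of the inputs and the earlier layers. Given these, the gates of a layer are independent, and gate $j$ outputs $1$ with probability $\alpha+(1-2\alpha)\varphi_j$. Inputs and gates are both called \emph{wires}, and the inputs form layer $0$.
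\end{definition}

We take $K$ to be an integer, and define rates
\[
b_d\coloneqq K^{-5},\qquad b_{\ell-1}\coloneqq K^{-24}b_\ell^5.
\]
Thus $b_0=K^{6-c_d}$, where $c_d\coloneqq11\cdot5^d$.

Let $\Unif$ be the uniform distribution on $\{0,1\}^2$. Let $\Thr(\varphi,\varphi')$ be the distribution of $(\mathbf 1[u<\varphi],\mathbf 1[u<\varphi'])$ for uniform $u\in[0,1]$. Set
\begin{equation}
\label{eq:gamma}
\Gamma_\ell(\varphi,\varphi')\coloneqq(1-2\alpha)\Thr(\varphi,\varphi')+2\alpha\left((1-b_\ell)\Thr(\tfrac12,\tfrac12)+b_\ell\,\Unif\right).
\end{equation}
The \emph{coupled evaluation} $(O,O')$ on inputs $(X,X')$ is generated layer by layer. Independently for each gate $j$ in layer $\ell$, we draw $(O_j,O'_j)$ from $\Gamma_\ell(\varphi_j(O),\varphi_j(O'))$. Here $O$ and $O'$ list all wires, including the inputs. Each of them is an ordinary evaluation of the circuit on its own input.

\begin{definition}
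\label{def:close}
Random inputs $(X,X')$ are \emph{close} if they are generated as follows, independently for each coordinate $i$. Draw two labels $c_i^0,c_i^1$ from any joint distribution. Draw bits $(z_i,z_i')$ from $(1-b_0)\Thr(\frac12,\frac12)+b_0\nu_i$, where the distribution $\nu_i$ may depend on the labels and has all four entries at least $1/8$. Set $X_i=c_i^{z_i}$ and $X_i'=c_i^{z_i'}$.
\end{definition}

\subsection{The Stability Theorem}

\begin{theorem}
\label{thm:stability}
Fix $d$, and let $K$ be sufficiently large in terms of $d$. Let $(O,O')$ be the coupled evaluation of a $(K,d)$-circuit on close inputs. Let $q$ be a wire chosen as a function of $O$ and independent randomness. Then $\Pr[O_q\ne O'_q]\le1/K$.
\end{theorem}

The plan is to generate nearly the same pair $(O,O')$ in a different way, in which every wire is a shallow decision tree. Both evaluations use the same trees, on assignments $z$ and $z'$ that can differ only in a sparse hidden set.

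\begin{proof}
For $1\le\ell\le d$, put $\eta_\ell\coloneqq b_\ell K^{-2}$ and $p_\ell\coloneqq\eta_\ell^2K^{-8}$. Then $b_{\ell-1}=p_\ell^2b_\ell$.

\medskip\noindent\emph{Coins.} The new process has stages $0,\ldots,d$. Each wire $v$ of layer $\ell$ owns a Boolean variable, its \emph{coin}, which is born at the end of stage $\ell$. At each later stage $m$ the coin faces two trials, and it survives each with probability $p_m$. After stage $d$ it faces a final trial, which it survives with probability $K^{-5}$. All trials are independent. A coin is \emph{live} until it fails a trial, and \emph{wild} if it never does. So a coin of layer $\ell$ is wild with probability $b_\ell$. We draw the whole lifetime of a coin at its birth.

Each coin also receives two values $(z_v,z_v')$ at birth. If it is not wild, both equal one fresh uniform bit. If it is wild, they are drawn from a distribution $\nu_v$ specified below. When a coin fails a trial, its variable is fixed to the common value $z_v=z'_v$. Thus $z$ and $z'$ are both consistent with every restriction that we make.

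The \emph{record} at a given time consists of the labels, the gate types and thresholds (defined below) drawn so far, the outcomes of the trials so far, and the values of the coins that have been fixed. Given only the record, the next round of trials is an ordinary random restriction of the live coins.

After stage $\ell$, every wire $i$ in layers $0,\ldots,\ell$ will have a decision tree $\mathcal T_i$ on the live coins. It has depth at most $K^3$ and is determined by the record. We \emph{define} $O_i=\mathcal T_i(z)$ and $O_i'=\mathcal T_i(z')$. At stage $0$ we use the labels and the distributions $\nu_i$ of Definition~\ref{def:close}, and $\mathcal T_i$ reads coin $i$ and returns the corresponding label.

\medskip\noindent\emph{Stage $\ell\ge1$.} Write $\eta,p,b$ for $\eta_\ell,p_\ell,b_\ell$. For a gate $j$ of layer $\ell$ and an assignment $y$ to the live coins, let $g_j(y)\coloneqq\varphi_j((\mathcal T_i(y))_i)$.
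\begin{enumerate}
\item Apply the first round of trials. For $k=1,\ldots,1/\eta$, let $F_{j,k}$ be the OR of all conjunctions of at most $K^7/\eta^2$ literals that force the restricted function $g_j$ to be at least $k\eta$. These DNFs decrease with $k$. Let $h_j\coloneqq\eta\sum_kF_{j,k}$, so that $0\le h_j\le g_j$.
\item Apply the second round of trials. If every $F_{j,k}$ now has a decision tree of depth at most $K^2$, then binary search computes $h_j$ in depth $K^2\lceil\log_2(1+1/\eta)\rceil\le K^3$. Otherwise redefine $h_j\coloneqq0$. In either case let $\hat g_j\coloneqq\min\{g_j,h_j+2\eta\}$.
\item Draw a type for gate $j$ and a uniform threshold $u_j\in[0,1]$. With probability $2\alpha$ the type is ``coin,'' and $\mathcal T_j$ returns the new coin $j$. Otherwise $\mathcal T_j\coloneqq\mathbf 1[u_j<h_j]$. Independently of these choices, coin $j$ is born, with
\begin{equation}
\label{eq:nu}
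\nu_j\coloneqq\Unif+\frac{1-2\alpha}{2\alpha b}\Big(\Thr(\hat g_j(z),\hat g_j(z'))-\Thr(h_j(z),h_j(z'))\Big).
\end{equation}
\end{enumerate}

Since $0\le\hat g_j-h_j\le2\eta$, each entry of $\nu_j$ is within $\eta/(\alpha b)\le1/K$ of $1/4$. So $\nu_j$ is a distribution with all entries at least $1/8$. Its first marginal depends only on the record and $z$, and its second only on the record and $z'$.

Now compare \eqref{eq:gamma} with \eqref{eq:nu}. Given everything drawn for the earlier layers, the pairs $(O_j,O_j')$ of layer $\ell$ are independent, with distributions exactly $\Gamma_\ell(\hat g_j(z),\hat g_j(z'))$. Say that the process \emph{fails} if $\hat g_j(z)\ne g_j(z)$ or $\hat g_j(z')\ne g_j(z')$ for some gate $j$. We have $g_j(z)=\varphi_j(O)$ and $g_j(z')=\varphi_j(O')$, so the new process can be coupled to the true one so that they agree until the first failure. Their total variation distance is therefore at most the failure probability.

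To bound that probability, we show that $z$ says little about which coins will survive.

\begin{claim}
\label{claim:posterior}
At the end of any stage, condition on the record and on the values $z_v$ of all coins born so far. Then the live coins survive the next trial independently, each with at most twice its unconditioned probability. The same holds with $z'$ in place of $z$.
\end{claim}

\begin{proof}[Proof of Claim]
Given its lifetime and everything drawn for earlier layers, coin $v$ takes the value $z_v$ with probability $1/2$ if it is not wild, and with some probability $\pi_v\in[1/4,3/4]$ if it is wild. The number $\pi_v$ is determined by the record and $z$. In particular, it does not involve $z'$ or any future trial. Hence, as a function of the remaining lifetimes, the likelihood of the record and $z$ is proportional to a product over live coins, in which coin $v$ contributes $\pi_v$ if it is wild and $1/2$ if not. The posterior is therefore a product distribution. The two possible factors for each coin have ratio at most $2$, which gives the bound.
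\end{proof}

\begin{claim}
\label{claim:failure}
The process fails with probability at most $K^{-2}$.
\end{claim}

\begin{proof}[Proof of Claim]
Consider a gate $j$ of layer $\ell$, and condition on the record and $z$ at the end of stage $\ell-1$. Let $w_i$ be the weights that certify $\varphi_j$ at $O$. Give coin $v$ the weight
\[
\widetilde w_v\coloneqq\sum_{i:\ \mathcal T_i\text{ reads }v\text{ on }z}w_i.
\]
These weights sum to at most $K^3$. A tree can change its output only if a coin on its path changes, so
\[
g_j(y)\ge g_j(z)-K\Big(\sum_{v:\,y_v\ne z_v}\widetilde w_v\Big)^{1/2}\qquad\text{for all }y.
\]
Call $v$ \emph{heavy} if $\widetilde w_v>\eta^2K^{-4}$. At most $K^7/\eta^2$ coins are heavy. By Claim~\ref{claim:posterior}, the other coins that survive the first round have expected total weight at most $2pK^3=2\eta^2K^{-5}$. By Fact~\ref{fact:chernoff}, this total is below $\eta^2K^{-2}$ except with probability $2^{-K^2}$. In that case, setting the surviving heavy coins as in $z$ forces $g_j\ge g_j(z)-\eta$. Then $h_j(z)\ge g_j(z)-2\eta$ after step 1. The same argument applies to $z'$.

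For step 2, condition only on the record, which determines $F_{j,k}$. By Fact~\ref{fact:switching}, this DNF fails to reach depth $K^2$ with probability at most $(9/K)^{K^2}\le2^{-K^2}$. A union bound over gates gives total failure probability at most $2^K(2+1/\eta_1)2^{-K^2}\le K^{-2}$.
\end{proof}

Finally, choose $q$ from $O$ in the new process. Condition on $z$, on the record at the end of stage $d$, and on the independent randomness used to choose $q$. These determine $q$, and also the at most $K^3$ coins that $\mathcal T_q$ reads on $z$. By Claim~\ref{claim:posterior}, each of those coins is wild with probability at most $2K^{-5}$. If none is wild, then $O_q=O'_q$. By Claim~\ref{claim:failure}, the true process therefore has $\Pr[O_q\ne O_q']\le3K^{-2}\le1/K$.
\end{proof}

\subsection{Resampling and Tilting the Inputs}

We use Theorem~\ref{thm:stability} in two ways. In both, $K$ is sufficiently large in terms of $d$.

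\begin{corollary}
\label{cor:resample}
Let $X$ have independent coordinates, and obtain $X'$ by resampling each of them independently with probability $b_0/2$. Then the conclusion of Theorem~\ref{thm:stability} holds.
\end{corollary}

\begin{proof}
Let the two labels be independent copies of $X_i$, and take $\nu_i=\Unif$.
\end{proof}

\begin{definition}
A $[0,1]$-valued function $f$ on a product space is \emph{$(\kappa,\eta)$-insensitive} if $|\E_\mu f-\E_{\mu'}f|\le\eta$ for all product distributions $\mu,\mu'$ such that each $\mu'_i$ has a density in $[1-\kappa,1+\kappa]$ with respect to $\mu_i$.
\end{definition}

The $\mu_i$ are arbitrary, and may be point masses. Insensitivity is preserved by taking averages and by replacing $f$ with $1-f$.

\begin{corollary}
\label{cor:coin}
In a $(K,d)$-circuit, the probability that a given gate outputs $1$ is a $(K^{-c_d},1/K)$-insensitive function of the inputs.
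\end{corollary}

\begin{proof}
Let $\lambda_i$ be the density of $\mu_i'$. Draw both labels independently from $\mu_i$, and let $\delta_i\coloneqq(\lambda_i(c_i^1)-\lambda_i(c_i^0))/2$. Then $|\delta_i|\le K^{-c_d}\le b_0/4$. Under $\nu_i$, let $z_i$ be uniform, and independently let $z_i'=1$ with probability $\frac12+\delta_i/b_0$. All entries of $\nu_i$ are at least $1/8$. Given the labels, $z_i$ is uniform and $\Pr[z_i'=1]=\frac12+\delta_i$. Hence $X_i\sim\mu_i$, while
\[
\Pr[X_i'=c]=2\mu_i(c)\left(\frac12+\frac{\lambda_i(c)-1}2\right)=\mu_i'(c).
\]
Now apply Theorem~\ref{thm:stability} with $q$ equal to the given gate.
\end{proof}

\section{Limitations of Queries to the Secret Unitary}

We now define our unitary. A \emph{row} $\rho$ consists of $27$ tables. They specify five-layer circuits $G_1,G_2,G_3,G_4,M$ and diagonal unitaries $Z_0,Z_1$, and we set
\begin{equation}
\label{eq:U}
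U_\rho\coloneqq G_1Z_0HG_2\cdot M\cdot G_3HZ_1G_4.
\end{equation}
Write $\rho=(\xi,r)$, where $r\in\mathbb Z_N^{5N}$ lists the table entries of $M$ and $\xi$ lists the rest. This section is devoted to the following theorem.

\begin{theorem}
\label{thm:decorrelation}
Let $0<\kappa,\eta\le1/2$. Let $\{f_q\}$ be a finite family of functions of a row, such that $f_q(\xi,\cdot)$ is $(\kappa,\eta)$-insensitive for all $q$ and $\xi$. Let $\rho,\rho'$ be independent uniform rows, and let $q$ be the output of an algorithm that makes $T$ queries to $U_\rho$. Then
\[
\left|\E f_q(\rho)-\E f_q(\rho')\right|=O\left(T\sqrt\eta+\frac{T^4}{\kappa N^{1/16}}\right).
\]
\end{theorem}

Note that the bound does not depend on the size of the family.

\subsection{A Covariance Inequality}

\begin{lemma}
\label{lem:cov}
Let $\theta$ be uniform on $(\mathbb R/2\pi\mathbb Z)^m$. Let $W$ be a smooth real function of $\theta$, and let $f$ be $(\kappa,\eta)$-insensitive with $0<\kappa,\eta\le1/2$. Then
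\[
|\mathrm{Cov}(W,f)|\le4\pi\left(\sqrt\eta\,\E\|\nabla W\|_2+\kappa^{-1}\E\|\nabla W\|_4\right).
\]
\end{lemma}

\begin{proof}
First consider any product distribution, and mean-zero functions $h_x$ of the individual coordinates with $|h_x|\le c_x$. We claim that
\begin{equation}
\label{eq:levelone}
\Big|\E\Big[f\sum_xh_x\Big]\Big|\le2\sqrt\eta\,\|c\|_2+\kappa^{-1}\|c\|_4.
\end{equation}
Assume $c\ne0$, and let $\lambda\coloneqq\min\{\sqrt\eta/\|c\|_2,\ \kappa/\|c\|_\infty\}$ and $\Lambda\coloneqq\prod_x(1+\lambda h_x)$. Insensitivity gives $|\E[f(\Lambda-1)]|\le\eta$. The terms in the expansion of $\Lambda$ are orthogonal, so
\[
\E\Big(\Lambda-1-\lambda\sum_xh_x\Big)^2\le e^\eta-1-\eta\le\eta^2.
\]
Thus the left side of \eqref{eq:levelone} is at most $2\eta/\lambda$, which proves the claim.

Next, let $I\subseteq[m]$ contain each index independently with probability $p$, and obtain $\theta'$ from $\theta$ by resampling the coordinates in $I$. Put $\gamma(p)\coloneqq\E[W(\theta)f(\theta')]$. Then $\mathrm{Cov}(W,f)=\gamma(0)-\gamma(1)$, and
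\[
-\gamma'(p)=\sum_x\Big(\E[W(\theta)f(\theta')\mid x\notin I]-\E[W(\theta)f(\theta')\mid x\in I]\Big).
\]
Let $k$ be the $2\pi$-periodic function with $k(t)=\pi-t$ on $[0,2\pi)$. It has mean zero and $|k|\le\pi$. For a smooth function $w$ on the circle, integration by parts gives $w(t')-\E w=\E_t[w'(t)k(t'-t)]$. Applying this in coordinate $x$, with all other coordinates of $\theta$ and $\theta'$ fixed, we obtain
\[
-\gamma'(p)=\frac1p\,\E\Big[f(\theta')\sum_{x\in I}\partial_xW(\theta)\,k(\theta'_x-\theta_x)\Big].
\]
Given $\theta$ and $I$, the distribution of $\theta'$ is a product. So \eqref{eq:levelone} applies with $c_x=\pi|\partial_xW(\theta)|\cdot\mathbf 1[x\in I]$. By Jensen's inequality over $I$,
\[
|\gamma'(p)|\le2\pi\sqrt\eta\,p^{-1/2}\,\E\|\nabla W\|_2+\pi\kappa^{-1}p^{-3/4}\,\E\|\nabla W\|_4.
\]
Integrating over $p\in(0,1)$ completes the proof.
\end{proof}

\subsection{Output Probabilities Have Spread Gradients}

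We begin with a small fact about random vectors.

\begin{lemma}
\label{lem:cubic}
Let $P(g)=\sum_{a,b,c}g_a\overline{g_b}g_cP_{abc}$ have coefficients in a Hilbert space, and let $g$ be a Haar-random unit vector in $\mathbb C^N$. Then some linear map $\lambda$ satisfies
\[
\E\|P(g)-\lambda(g)\|^2\le2N^{-3}\sum_{a,b,c}\|P_{abc}\|^2.
\]
\end{lemma}

\begin{proof}
Let $x$ be a standard complex Gaussian vector. Write $x=\|x\|g$, where $g$ is independent of $\|x\|$. By Wick's formula, the polynomials $x_a\overline{x_b}x_c-\delta_{ab}x_c-\delta_{bc}x_a$ have inner products $\delta_{bb'}(\delta_{aa'}\delta_{cc'}+\delta_{ac'}\delta_{ca'})$. So $\E\|P(x)-\lambda_0(x)\|^2\le2\sum\|P_{abc}\|^2$ for a linear map $\lambda_0$. The conditional expectation of $P(x)-\lambda_0(x)$ given $g$ is $\E\|x\|^3\cdot P(g)-\E\|x\|\cdot\lambda_0(g)$. Now use Jensen's inequality and $\E\|x\|^3\ge N^{3/2}$.
\end{proof}

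In the next lemma, $G_1,\ldots,G_4$ have uniform tables, but the phases in $Z_0$, $Z_1$, and $M$ are uniform on the whole circle. Let $\omega$ denote all these choices, and let $U$ be given by \eqref{eq:U}. The phases of $M$ are $e^{i\theta_x}$ for $x=(j,y)\in[5]\times\{0,1\}^n$, and gradients are taken with respect to $\theta$.

\begin{lemma}
\label{lem:gradient}
Let $W_q(\omega)$ be the probability that an algorithm making $T$ queries to $U$ outputs $q$. Then
\[
\sum_q\E\|\nabla W_q\|_2=O(T)\qquad\text{and}\qquad\sum_q\E\|\nabla W_q\|_4=O\left(T^4N^{-1/16}\right).
\]
\end{lemma}

\begin{proof}
Purify the algorithm, so that $W_q=\|\Pi_q\psi_U\|^2$ for a final state $\psi_U$ and a projective measurement $\{\Pi_q\}$. For a random family of vectors $a=(a_x)_x$, define the norms
\[
\|a\|_{(2)}^2\coloneqq\E\sum_x\|a_x\|^2,\qquad
\|a\|_{(4)}^2\coloneqq\E\sum_q\Big(\sum_x\|\Pi_qa_x\|^4\Big)^{1/2}.
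\]
Then $\|a\|_{(4)}\le\|a\|_{(2)}$. We have $|\partial_xW_q|\le2\|\Pi_q\psi_U\|\,\|\Pi_q\partial_x\psi_U\|$. So by Cauchy--Schwarz, it suffices to show that
\[
\|\nabla\psi_U\|_{(2)}=O(T)\qquad\text{and}\qquad\|\nabla\psi_U\|_{(4)}=O\left(T^4N^{-1/16}\right).
\]

\medskip\noindent\emph{Derivatives as insertions.} For Hermitian $X$ and $Y$, define
\[
D_U[X]\coloneqq-i\,\partial_t\,\psi_{e^{itX}U}\big|_{t=0},\qquad
D'_U[Y,X]\coloneqq-i\,\partial_t\,D_{e^{itY}U}[X]\big|_{t=0},
\]
and extend these complex-linearly to all matrices. The operation defining $D_U$ sends the query types $U,U^\dagger,U^{\mathsf T},\overline U$ to $XU$, $-U^\dagger X$, $U^{\mathsf T}X^{\mathsf T}$, $-X^{\mathsf T}\overline U$. So $D_U[X]$ is a sum of $4T$ terms. Each is a run of the algorithm with $\pm X$ or $\pm X^{\mathsf T}$ inserted next to one query, together with a projector on the control register. Likewise, $D'_U[Y,X]$ is a sum of $16T^2$ terms with two insertions each. Hence
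\[
\|D_U[X]\|\le4T\|X\|,\qquad\|D'_U[Y,X]\|\le16T^2\|Y\|\,\|X\|.
\]
Summing over the orthonormal basis of Pauli matrices divided by $\sqrt N$ gives
\begin{equation}
\label{eq:HS}
\|D_U\|_{\HS}^2\le16T^2N,\qquad\|D'_U\|_{\HS}^2\le256T^4N^2.
\end{equation}

Let $V_j$ be the product of all factors in \eqref{eq:U} to the left of the $j$th phase layer of $M$. For $x=(j,y)$, let $v_x\coloneqq V_j\ket y$ and $P_x\coloneqq v_xv_x^\dagger$. Then $\partial_xU=iP_xU$, so $\partial_x\psi_U=iD_U[P_x]$. From now on, $s,s',s''$ denote independent uniformly random diagonal $\pm1$ matrices. For any linear map $J$,
\begin{equation}
\label{eq:signs}
\sum_y\|J[P_{(j,y)}]\|^2=\E_{s''}\|J[V_js''V_j^\dagger]\|^2.
\end{equation}
Taking $J=D_U$ gives $\|\nabla\psi_U\|_{(2)}^2\le80T^2$, which is the first bound.

\medskip\noindent\emph{Two rotations.} Let $Q_0\coloneqq G_1$ and $Q_1\coloneqq UG_4^\dagger$. For $\sigma\in\{0,1\}$, let $S_\sigma\coloneqq Q_\sigma sQ_\sigma^\dagger$ and $S'_\sigma\coloneqq Q_\sigma s'Q_\sigma^\dagger$. Let $\omega^{\sigma,ts}$ be the result of multiplying $Z_\sigma$ by $e^{its}$. This rotation preserves the distribution of $\omega$, and it sends $U$ to $e^{itS_\sigma}U$. For a matrix $X$, put
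\[
X^{0,ts}\coloneqq e^{itS_0}Xe^{-itS_0},\qquad X^{1,ts}\coloneqq X.
\]
Because diagonal matrices commute, each of $X=P_x,S_0,S_1,S_0',S_1'$ is sent to $X^{\sigma,ts}$ when $\omega$ is replaced by $\omega^{\sigma,ts}$.

For a linear map $J=J(\omega)$ on matrices, define two new maps, with derivatives taken at $t=0$:
\begin{align*}
(\cL J)(\omega)[X]&\coloneqq-i\sum_{\sigma}(-1)^\sigma\,\E_s\,\partial_t\,J(\omega^{\sigma,ts})\left[S_\sigma X^{\sigma,ts}\right],\\
(\cR J)(\omega)[X]&\coloneqq\phantom{-}i\sum_{\sigma}(-1)^\sigma\,\E_s\,\partial_t\,J(\omega^{\sigma,ts})\left[X^{\sigma,ts}S_\sigma\right].
\end{align*}
Regard $D=D_U$ as a function of $\omega$, and let $\Err\coloneqq\cL\cR D-D$. The second bound follows from the triangle inequality and the next two claims.

\begin{claim}
$\|((\cL\cR D)[P_x])_x\|_{(4)}=O(T^3nN^{-1/4})$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\Phi^{\sigma\tau}_x(\omega,s,s')\coloneqq D_U[S_\sigma P_xS'_\tau]$. By the transformation rule above,
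\[
(\cL\cR D)[P_x]=\sum_{\sigma,\tau}(-1)^{\sigma+\tau}\,\E_{s,s'}\,\partial_t\partial_{t'}\,\Phi_x^{\sigma\tau}\left((\omega^{\sigma,ts})^{\tau,t's'},s,s'\right)\Big|_{t=t'=0}.
\]
The expression being differentiated is a trigonometric polynomial of degree $O(T)$ in each of $t$ and $t'$. As a family of functions of $(\omega,s,s')$, it has the same $(4)$-norm for all $t,t'$, since the rotations preserve the measure. By Jensen's inequality and two uses of Fact~\ref{fact:bernstein}, the norm in the claim is at most $O(T^2)\max_{\sigma,\tau}\|\Phi^{\sigma\tau}\|_{(4)}$.

Let $h_x^\sigma\coloneqq Q_\sigma^\dagger v_x$, and let $\mu$ be the largest squared modulus of an entry of any $h_x^\sigma$. We have $h_x^0=Z_0HG_2m_x$ and $h_x^1=Z_1^\dagger HG_3^\dagger m'_x$, for unit vectors $m_x,m_x'$ that depend only on $M$. The leftmost factor of $G_2$, and of $G_3^\dagger$, is an independent random phase layer. Hoeffding's inequality therefore shows that each entry has squared modulus above $\lambda/N$ with probability at most $4e^{-\lambda/4}$. There are $10N^2$ entries, so $\E\mu^2=O(n^2/N^2)$.

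Now expand
\[
\Phi_x^{\sigma\tau}=\sum_{y,y'}s_ys'_{y'}\,h_x^\sigma(y)\,\overline{h_x^\tau(y')}\;D_U\left[Q_\sigma\ket y\!\bra{y'}Q_\tau^\dagger\right].
\]
For fixed $\omega$, this gives $\E_{s,s'}\|\Pi_q\Phi_x^{\sigma\tau}\|^2\le\mu^2\|\Pi_qD_U\|_{\HS}^2$. By Jensen's inequality and Fact~\ref{fact:bonami},
\[
\E_{s,s'}\Big(\sum_x\|\Pi_q\Phi_x^{\sigma\tau}\|^4\Big)^{1/2}\le9\sqrt{5N}\,\mu^2\,\|\Pi_qD_U\|_{\HS}^2.
\]
Summing over $q$ and using \eqref{eq:HS}, we get $\|\Phi^{\sigma\tau}\|_{(4)}^2=O(T^2n^2N^{-1/2})$.
\end{proof}

\begin{claim}
$\|(\Err[P_x])_x\|_{(2)}^2=O(T^8N^{-1/8})$.
\end{claim}

\begin{proof}[Proof of Claim]
Expand the derivatives in $\cL\cR D$ by the product rule. Each derivative inserts a sign matrix at one of $O(T)$ places. Write each control projector as an average of two unitaries. Then $\Err[X]$ is an average of sums of $O(T^3)$ terms. Each term is the output of a circuit with one insertion of $X$ or $X^{\mathsf T}$, whose other gates are unitary and include $O(T)$ queries to $G_1,\ldots,G_4$. In particular, $\|\Err[I]\|=O(T^3)$.

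By \eqref{eq:signs}, the quantity in the claim is $\sum_j\E\|\Err[V_js''V_j^\dagger]\|^2$. The matrix $V_js''V_j^\dagger$ is unitary, and it or its transpose can be applied with $O(1)$ queries to the $G_i$. So the quantity is a sum of $O(T^6)$ averaged real parts of inner products. Each of these is the bias of a Hadamard test that makes $O(T)$ queries to the $G_i$. By four uses of Theorem~\ref{thm:gkt}, replacing $G_1,\ldots,G_4$ with independent Haar-random unitaries changes the quantity by $O(T^8N^{-1/8})$. We make this replacement for the rest of the proof. Now $U,G_1,G_4,V_j$ are independent and Haar-random, for each $j$.

Since $S_0^2=I$, direct differentiation gives
\begin{align}
(\cL D-D)[X]&=-\E_sD_U[S_0XS_0]+\E_sD'_U[S_0,S_0X]-\E_sD'_U[S_1,S_1X],\label{eq:LD}\\
(\cR D-D)[X]&=-\E_sD_U[S_0XS_0]-\E_sD'_U[S_0,XS_0]+\E_sD'_U[S_1,XS_1].\label{eq:RD}
\end{align}
Let $g^\sigma_y$ denote the columns of $Q_\sigma$. The average of $S_0XS_0$ is the diagonal part of $X$ in the basis $(g^0_y)$. So the first term in each line has squared Hilbert--Schmidt norm
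\[
\sum_y\|D_U[g^0_y(g^0_y)^\dagger]\|^2=\E_s\|D_U[S_0]\|^2\le16T^2.
\]

The other two terms nearly cancel. Fix $U$, and let $\Omega_\sigma[X]\coloneqq\E_sD'_U[S_\sigma,S_\sigma X]$. The matrices $g\bra e$, with $g$ a column of $Q_\sigma$ and $e\in\{0,1\}^n$, form an orthonormal basis, and on this basis
\[
\Omega_\sigma[g\bra e]=D'_U[gg^\dagger,g\bra e].
\]
Apply Lemma~\ref{lem:cubic} to $P(g)\coloneqq(D'_U[gg^\dagger,g\bra e])_e$, whose coefficients have total squared norm $\|D'_U\|_{\HS}^2$. The resulting linear map $\lambda=(\lambda_e)_e$ defines a linear map $\Omega$ on matrices by $\Omega[g\bra e]\coloneqq\lambda_e(g)$. This map depends only on $U$, and not on $\sigma$. Given $U$, each of the $N$ columns of $Q_\sigma$ is Haar-random. So by \eqref{eq:HS},
\[
\E\|\Omega_\sigma-\Omega\|_{\HS}^2\le N\cdot2N^{-3}\cdot256T^4N^2=O(T^4).
\]
Hence \eqref{eq:LD} gives $\E\|\cL D-D\|_{\HS}^2=O(T^4)$. The same bound follows for \eqref{eq:RD}, using the basis $\ket eg^\dagger$ and applying Lemma~\ref{lem:cubic} to $\overline g$.

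Next, write $\Err=\cL J+(\cL D-D)$ with $J\coloneqq\cR D-D$. In the definition of $\cL J$, the map $X\mapsto S_\sigma X^{\sigma,ts}$ preserves the trace inner product, the rotation preserves the measure, and the dependence on $t$ has degree $O(T)$. So Fact~\ref{fact:bernstein} gives $\E\|\cL J\|_{\HS}^2\le O(T^2)\E\|J\|_{\HS}^2$. We conclude that $\E\|\Err\|_{\HS}^2=O(T^6)$.

Finally, $\Err$ depends only on $(U,G_1,G_4)$, so each $v_x$ is a Haar-random vector independent of it. The formula for the fourth moments of such a vector gives
\[
\sum_x\E\|\Err[P_x]\|^2=5N\cdot\frac{\E\|\Err\|_{\HS}^2+\E\|\Err[I]\|^2}{N(N+1)}=O\left(\frac{T^6}N\right).\qedhere
\]
\end{proof}
This completes the proof of the lemma.
\end{proof}

\subsection{Application to Insensitive Functions}

\begin{proof}[Proof of Theorem~\ref{thm:decorrelation}]
Write $\rho'=(\xi',r')$. We first replace $r$ by $r'$ in the argument of $f_q$, and then replace $\xi$ by $\xi'$.

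Generate the tables of $Z_0,Z_1,M$ by rounding continuous uniform phases. Running the algorithm on the unrounded unitary changes its output distribution by $O(T/N)$ in total variation. As a function of the unrounded phases $\theta$ of $M$, each $f_q$ is still $(\kappa,\eta)$-insensitive, because rounding preserves bounds on densities. Therefore
\[
\left|\E f_q(\xi,r)-\E f_q(\xi,r')\right|\le O(T/N)+\sum_q\E\left|\mathrm{Cov}_\theta(W_q,f_q)\right|,
\]
where the last expectation is over everything except $\theta$. By Lemmas~\ref{lem:cov} and~\ref{lem:gradient}, the right side is $O(T\sqrt\eta+T^4N^{-1/16}/\kappa)$.

The quantity $\E f_q(\xi,r')$ is the acceptance probability of a procedure that samples $\xi$ and $r'$ itself and makes $O(T)$ queries to $M$. The same is true of $\E f_q(\xi',r')$, with $\xi'$ sampled as well. By Theorem~\ref{thm:gkt}, each changes by $O(T^2N^{-1/8})$ if $M$ is made Haar-random. In that case $U$ is independent of $\xi$, hence so is $q$, and the two quantities are equal.
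\end{proof}

\section{Weak \texorpdfstring{$\QMA$}{QMA}, Strong Pseudorandomness}

We can now prove the main result.

\begin{theorem}
\label{thm:main}
There is a classical oracle $\cO$ such that:
\begin{enumerate}[(a)]
\item Every promise problem in $\QMA^\cO$, $\QMA(2)^\cO$, $\mathsf{QIP}^\cO$, or $\mathsf{QMIP}^\cO$ is solved by a deterministic polynomial-time algorithm with oracle $\cO$.
\item A strong pseudorandom unitary exists relative to $\cO$. Every polynomial-time adversary with quantum advice has advantage $2^{-\Omega(n)}$, where the implied constant depends on the adversary.
\end{enumerate}
\end{theorem}

We describe a distribution over oracles, and show that both parts hold with probability $1$.

\subsection{The Oracle and the Collapse}

The oracle has two parts, $\cO=(A,B)$. For each $n$, the region $A_n$ stores an independent uniform row $\rho_k$ for every key $k\in\{0,1\}^n$, at addresses of length between $n$ and $O(n)$. Our pseudorandom unitary is $U_k\coloneqq U_{\rho_k}$. A query to it can be implemented in polynomial time with $O(n)$ queries to $A_n$.

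The part $B$ is defined recursively, as in \cite{BM99,AIK22}. Encode verifiers so that a description of length $m$ has at most $m$ oracle gates, each on addresses of length at most $m$. To each description $V$ of length $m\ge10$, assign $300m$ addresses $\langle V,j\rangle$ of length $m^2$. In order of increasing $m$, and independently given $A$ and the shorter addresses, set
\[
B(\langle V,j\rangle)=1\quad\text{with probability}\quad\frac{1+\val_V(\cO)}3.
\]
This is well defined, since $V$ reads only shorter addresses. All unused addresses hold $0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Given $V$, output the majority of its $300m$ bits. If $\val_V(\cO)\ge2/3$, each bit is $1$ with probability at least $5/9$. If $\val_V(\cO)\le1/3$, each is $1$ with probability at most $4/9$. By Hoeffding's inequality, the probability that $V$ satisfies the promise but the majority is wrong is at most $e^{-600m/324}\le4^{-m}$. There are at most $2^m$ descriptions of length $m$. So by the Borel--Cantelli lemma, with probability $1$ only finitely many answers are wrong, and those can be hardwired.
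\end{proof}

\subsection{Security}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Fix an adversary $\cA$, and a polynomial $T=T(n)\ge n$ that bounds its running time and its number of advice qubits. Write $\Delta(\chi,\cO)$ for its advantage with advice $\chi$. We may assume that one advice bit negates the output, so that $\max_\chi\Delta=\max_\chi|\Delta|$. We will show that
\begin{equation}
\label{eq:goal}
\E_\cO\max_\chi\Delta(\chi,\cO)\le2^{-\Omega(n)}.
\end{equation}
Markov's inequality, the Borel--Cantelli lemma, and a union bound over the countably many pairs $(\cA,T)$ then finish the proof.

\medskip\noindent\emph{The oracle as a circuit.} Choose a constant $d$ with $T<n^{2^d}$ for large $n$, and let
\[
K\coloneqq\left\lfloor N^{1/(32c_d^2)}\right\rfloor=2^{\Omega(n)}.
\]
Condition on all regions of $A$ other than $A_n$, and on the bits of $B$ for verifiers of length below $n$. These are independent of $A_n$. The rest of the oracle that $\cA$ can reach is contained in a noisy circuit with $\alpha=1/3$. Its inputs are the $N$ rows of $A_n$. Its $\ell$th layer consists of the bits $\langle V,j\rangle$ whose verifier has length $m\le T$ with $n^{2^{\ell-1}}\le m<n^{2^\ell}$. A verifier of length $m$ reads only the bits of verifiers of length at most $\sqrt m$, which lie in earlier layers or have been fixed. By Lemma~\ref{lem:certified}, this is a $(K,d)$-circuit for large $n$. We identify an evaluation of the circuit with the oracle that it describes.

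\medskip\noindent\emph{Making the advice forget.} Define a Markov chain on evaluations. In one step, choose a set $R$ of keys, each with probability $\eps\coloneqq b_0/2$, and resample their rows. Then draw the new gate values from the coupled evaluation, conditioned on the old ones. The true distribution is stationary. Since \eqref{eq:gamma} is symmetric, the joint distribution of $R$ and the two evaluations is unchanged when the evaluations are swapped.

Run the chain from the true distribution for $L\coloneqq\lceil K^{1/4}\rceil$ steps, obtaining $O^{(0)},\ldots,O^{(L)}$. Let $\chi$ be optimal advice for $O^{(0)}$. The number $(1+\Delta(\chi,O))/2$ is the acceptance probability of an algorithm that plays the whole security game using $O(T^2)$ queries to $O$. Its sampled query on $(\chi,O^{(t)})$ is independent of $O^{(t+1)}$ given $O^{(t)}$. So Corollary~\ref{cor:resample} and Lemma~\ref{lem:bbbv} show that each step changes $\E\Delta(\chi,O^{(t)})$ by $O(T^2K^{-1/2})$. Hence, for every $t\le L$,
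\begin{equation}
\label{eq:drift}
\E\Delta(\chi,O^{(0)})\le\E\Delta(\chi,O^{(t)})+O(T^2K^{-1/4}).
\end{equation}
By the Markov property,
\[
I(\chi:O^{(t)}\mid O^{(t+1)})=I(\chi:O^{(t)})-I(\chi:O^{(t+1)}).
\]
These terms sum to at most $T$ by Fact~\ref{fact:info}. Fix $t<L$ for which the term is at most $T/L$.

Write $O'\coloneqq O^{(t)}$ and $O\coloneqq O^{(t+1)}$, and let $R$ be the set resampled in this step. Choose $k$ uniformly from $R$, and let $\rho$ be row $k$ of $O'$. If $R$ is empty, which has probability at most $e^{-\eps N}$, let $k$ and $\rho$ be fresh and uniform instead. We note three properties.
\begin{itemize}
\item The key $k$ is uniform and independent of $(\chi,O')$.
\item By the swap symmetry, we may also regard $O'$ as obtained from $O$ by one step of the chain. In particular, $\rho$ is uniform and independent of $(O,R,k)$.
\item Given $O'$, the advice is independent of $(O,R,k,\rho)$. So $I(\chi:O',R,k,\rho\mid O)\le T/L$.
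\end{itemize}
Let $\bar\chi$ be the conditional average of $\chi$ given $O$. By the third property and Fact~\ref{fact:info}, using $\bar\chi$ in place of $\chi$ changes any probability by at most $\sqrt{T/L}$.

\medskip\noindent\emph{Removing the secret row.} The main step is that access to $U_\rho$ does not help the adversary find a difference between $O$ and $O'$.

\begin{claim}
\label{claim:find}
Let $q$ be the sampled query to $O$ of $\cA^{O,U_\rho}(\bar\chi)$. Then $\Pr[O(q)\ne O'(q)]=O(T^4K^{-1/2})$.
\end{claim}

\begin{proof}[Proof of Claim]
Fix $O$. For the address $q$ of a gate, let $f_q(\rho)\coloneqq\Pr[O(q)\ne O'(q)\mid O,\rho]$. For any other address let $f_q\coloneqq\eps$, which is an upper bound on the same probability. It suffices to bound $\E f_q(\rho)$.

We check that the $f_q$ are insensitive. Given $O$ and the earlier layers of $O'$, a gate $j$ in layer $\ell$ has $O'_j=1$ with probability $\beta_j(\varphi_j(O'))$. Here $\beta_j(\varphi')$ is the probability, under $\Gamma_\ell(\varphi_j(O),\varphi')$, that the second bit is $1$ given that the first is $O_j$. Recall that $\alpha=1/3$. The first bit takes each value with probability at least $1/3$, and every entry of $\Gamma_\ell$ is at least $b_0/6$. The entries whose second bit is $1$ are nondecreasing in $\varphi'$, with slope at most $1/3$. So $\beta_j$ is nondecreasing and $1$-Lipschitz, with values in $[1/K',1-1/K']$ for $K'\coloneqq6/b_0$. We can therefore write
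\[
\beta_j\circ\varphi_j=\frac1{K'}+\left(1-\frac2{K'}\right)\widetilde\varphi_j
\]
for a $4T$-certified function $\widetilde\varphi_j$ of the oracle bits.

Now write $\rho=(\xi,r)$, and also fix $R$, $k$, $\xi$, and the other resampled rows. The gates of $O'$ then form a $(K',d)$-circuit whose inputs are the entries of $r$. We have $K\le K'\le K^{c_d}$. So by Corollary~\ref{cor:coin}, and by averaging over $R$, $k$, and the other rows, each $f_q(\xi,\cdot)$ is $(K^{-c_d^2},1/K)$-insensitive.

With $O$ fixed, $q$ is the output of an algorithm that depends on $\rho$ only through at most $T$ queries to $U_\rho$. Also $K^{c_d^2}N^{-1/16}\le N^{-1/32}\le1/K$. Thus Theorem~\ref{thm:decorrelation} gives
\[
\E f_q(\rho)\le\E f_q(\rho')+O(TK^{-1/2}+T^4K^{-1})
\]
for an independent row $\rho'$. Finally, average over $O$. In $\E f_q(\rho')$, the address $q$ is chosen from $O$ and from randomness that is independent of the step of the chain. So this term is at most $1/K+\eps$ by Corollary~\ref{cor:resample}.
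\end{proof}

We now pass from the real experiment for $(\chi,O')$ to the ideal one. Each line below shows the change in acceptance probability from the line above it.
\begin{center}
\begin{tabular}{lllll}
\hline
Oracle & Unitary & Advice & Change & Reason\\
\hline
$O'$ & $U_k$ & $\chi$ & & \\
$O'$ & $U_\rho$ & $\bar\chi$ & $\sqrt{T/L}+e^{-\eps N}$ & Fact~\ref{fact:info}\\
$O$ & $U_\rho$ & $\bar\chi$ & $O(T^3K^{-1/4})$ & Claim~\ref{claim:find} and Lemma~\ref{lem:bbbv}\\
$O$ & Haar & $\bar\chi$ & $O(T^2N^{-1/8})$ & Theorem~\ref{thm:gkt}, applied to $M$\\
$O'$ & Haar & $\bar\chi$ & $O(TK^{-1/2})$ & Corollary~\ref{cor:resample} and Lemma~\ref{lem:bbbv}\\
$O'$ & Haar & $\chi$ & $\sqrt{T/L}$ & Fact~\ref{fact:info}\\
\hline
\end{tabular}
\end{center}
The use of Theorem~\ref{thm:gkt} is valid because $\rho$ is independent of $O$, which determines $\bar\chi$. Summing the changes gives $\E\Delta(\chi,O')=O(T^3K^{-1/8})$. Since $K=2^{\Omega(n)}$, this and \eqref{eq:drift} prove \eqref{eq:goal}.
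\end{proof}

\section{Open Problems}

\subsection{Publicly Verifiable States}

Cakan \cite{Cak26} obtains public-key quantum money when $\mathsf{P}=\QCMA$. Can it exist relative to a classical oracle with $\mathsf{P}=\QMA$? A first step would be a classical oracle relative to which $\mathsf{P}=\QMA$ but $\QMA$ witnesses are hard to prepare. A unitary oracle against search-to-decision reductions for $\QMA$ is known \cite{INNRY22}. Our proof does not apply directly, because it relies on the adversary being unable to tell whether its challenge comes from the oracle at all.

\subsection{Exponential Security}

Our rate $b_0$ is $K^{-\exp(O(d))}$, so the argument does not reach adversaries that query addresses of exponential length. Can the dependence on $d$ in Theorem~\ref{thm:stability} be reduced to $K^{-O(d)}$, as for $\mathsf{AC^0}$ circuits? Can the unitaries be made secure against time $2^{\Omega(n)}$?

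\subsection{Fewer Layers}

The outer factors in \eqref{eq:U} are there for the proof of Lemma~\ref{lem:gradient}. We expect that the five-layer circuit of \cite{GKT26} is already secure when $B$ is defined as above, but we have not proved this.

\end{document}
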